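\documentclass[a4paper]{amsart}
\usepackage{amsthm,mathtools,amssymb}
\usepackage[colorlinks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\eps}{\varepsilon}

\title[Degrees of algebraic cycles on hypersurfaces]{Degrees of algebraic cycles on hypersurfaces of fixed degree: divisibility in a linear range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let \(X\subset\PP^{n+1}\) be a very general complex hypersurface of degree
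\(d\geq 3\). We prove that \(d\) divides the degree of every subvariety of \(X\)
of dimension at least \((17n+2)/35\). Thus, as \(n\) grows, the integral Hodge
conjecture fails with the largest possible defect in a positive proportion of all
cohomological degrees, even for cubics. The same holds for sums of very general
forms in five separate variables. The proof rests on a vanishing theorem for
cycle classes with finite coefficients which survives arbitrary base change.
Through the cylinder map, we also obtain non-algebraic integral Hodge classes on
the variety of lines of a cubic.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let \(X\subset\PP^{n+1}\) be a smooth complex hypersurface of degree \(d\). For
\(2r<n\), the Lefschetz theorem says that the degree identifies
\(\HH_{2r}(X,\Z)\) with \(\Z\). All elements of this group are Hodge classes, and
linear sections of \(X\) give the multiples of \(d\). Hence the \emph{defect}
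\[
\mathrm{Z}_{2r}(X)\coloneqq\operatorname{coker}\bigl(\CH_r(X)\to\HH_{2r}(X,\Z)\bigr)
\]
is a quotient of \(\Z/d\). The integral Hodge conjecture for \(r\)-cycles holds
exactly when \(X\) carries an \(r\)-cycle of degree one.

For cubics of small dimension the answers are positive. The integral Hodge
conjecture holds for cubic fourfolds by Voisin~\cite{Voisin}, and for cubic
fivefolds because they contain planes, see~\cite{FuTian}. Shen~\cite{Shen}
and Lyu~\cite{Lyu} studied integral cycles on a cubic \(X\) through its variety
of lines \(F(X)\). Lyu proved that the cylinder map
\(\CH_{r-1}(F(X))\to\CH_r(X)\) is surjective for \(1\leq r<n-1\), and deduced the
integral Hodge and Tate conjectures for one-cycles on \(F(X)\) when \(n=4\).
For one-cycles on arbitrary rationally connected varieties, the integral Hodge
conjecture is the subject of a recent paper of Hu and Wu~\cite{HuWu}.

In large degree the picture is different. Griffiths and Harris~\cite{GH}
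conjectured that \(d\) divides the degree of every curve on a very general
threefold of degree \(d\geq 6\) in \(\PP^4\). Koll\'ar~\cite{Trento} showed that
\(\mathrm{Z}_2(X)\) can be nonzero, by specializing \(X\) to a generic projection.
Paulsen~\cite{Paulsen} refined this method and obtained
\(\mathrm{Z}_{2r}(X)=\Z/d\) for \(0<2r<n\) and a set of degrees \(d\) of positive
density. In these results \(d\) is very large compared with \(n\), so that \(X\)
is of general type.

Here we fix the degree and let the dimension grow. The main result is the
following.

\begin{theorem}[=Theorem~\ref{thm:general}]\label{intro:general}
Let \(X\subset\PP^{n+1}\) be a very general complex hypersurface of degree
\(d\geq3\). Then \(d\) divides the degree of every subvariety of \(X\) of
dimension
\[
r\geq\frac{17n+2}{35}.
\]
\end{theorem}

Topology explains this divisibility only for \(r>n/2\). The theorem goes below
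that bound by an amount linear in \(n\), uniformly in \(d\). It follows by
specialization from a stronger statement, about hypersurfaces whose number of
moduli is only linear in \(n\).

\begin{theorem}[=Theorem~\ref{thm:sums}]\label{intro:sums}
Let \(d\geq 3\) and \(n+2=5b+s\) with \(s\geq0\). Let \((g_1,\dots,g_b)\) be a
very general tuple of forms of degree \(d\) in five variables, and let
\(X\subset\PP^{n+1}\) be the smooth hypersurface
\[
g_1(\mathbf{x}_1)+\dots+g_b(\mathbf{x}_b)+w_1^d+\dots+w_s^d=0 .
\]
If \(0\leq 7(n-2r)<b\), then \(d\) divides the degree of every \(r\)-dimensional
subvariety of \(X\).
\end{theorem}

We do not determine the exact threshold, and we do not expect \(17/35\) to be
optimal. A general cubic contains linear spaces of dimension about
\(\sqrt{6n}\), see~\cite{DM}. The cubics of Theorem~\ref{intro:sums} with \(s=0\)
contain the join of \(b\) lines, which has dimension about \(2n/5\). The ranges
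between these bounds and ours are not treated here.

Let us describe the proof. The group \(\mu\) of \(d\)-th roots of unity acts on
\(\CC^{n+2}\) by scaling. The cone over an \(r\)-cycle of \(X\) has a
\(\mu\)-equivariant class of degree \(j=n-2r\), with coefficients in the
cohomology of the Milnor fibre. This class records the degree of the cycle modulo
\(d\). We would like to show that it vanishes when \(X\) moves, as in Nori's
connectivity theorem~\cite{Nori}. However, the class is torsion, and the cycle is
defined only over an unknown finite cover of the parameter space. So neither Hodge
theory nor a trace argument applies.

\begin{proposition}[see Proposition~\ref{prop:vanishing}]
Let \(g_1,\dots,g_b\) move independently along a suitable curve of forms, and let
\(7j<b\). Then, after any generically finite base change, the equivariant classes
of degree \(j\) of algebraic cycles vanish modulo \(d\) over a dense open subset
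of the base.
\end{proposition}

There are three ingredients. In Section~\ref{sec:milnor} we show that the homology
of the Milnor fibre of \(g_i\) is generated by cycles which, at certain degenerate
forms, are swept out by a \(\Gm\)-action. In Section~\ref{sec:vanishing} we deduce
from Artin's vanishing theorem that a class of degree \(j\), on any cover, is
detected on the locus where at least \(b-j\) of the forms are degenerate. Finally,
an algebraic class cannot be detected there, because so many copies of \(\Gm\)
push it into a range where motivic cohomology is zero.

The use of degenerations and weights to obstruct torsion classes has precedents in
the work of Bloch and Esnault~\cite{BE} and Schoen~\cite{Schoen}. Degenerations in
several parameters, combined with arbitrary base change, were used by Engel, de
Gaay Fortman and Schreieder~\cite{EGFS} to disprove the integral Hodge conjecture
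for abelian varieties, see also~\cite{ES}. Our way of controlling covers by
perverse sheaves is suggested by Bhatt's work on absolute integral
closures~\cite{Bhatt}.

Section~\ref{sec:applications} contains the consequences for the integral Hodge
and Tate conjectures.

\begin{corollary}[=Corollaries~\ref{cor:hodge} and~\ref{cor:lines}]
Let \(X\subset\PP^{n+1}\) be very general of degree \(d\geq3\), and let
\((17n+2)/35\leq r<n/2\). Then \(\mathrm{Z}_{2r}(X)=\Z/d\). If \(d=3\), the
integral Hodge conjecture also fails for \((r-1)\)-cycles on \(F(X)\).
\end{corollary}

Throughout, varieties are complex, \(d\geq3\) is fixed, and \(\Lambda=\Z/d\).
Cohomology means sheaf cohomology in the classical topology, with coefficients in
\(\Lambda\) unless others are indicated.

\section{The Milnor lattice of a form in five variables}\label{sec:milnor}

Call a form \(g\) of degree \(d\) in \(k\) variables \emph{nondegenerate} if its
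only critical point is the origin. Its Milnor fibre \(g^{-1}(1)\) is then homotopy
equivalent to a bouquet of \((k-1)\)-spheres. We put
\[
L(g)\coloneqq\widetilde{\HH}_{k-1}(g^{-1}(1),\Z)=\HH_k\bigl(g^{-1}[0,1],g^{-1}(1);\Z\bigr).
\]
We use the following standard facts, see~\cite{Milnor,ST,AGV}.
\begin{itemize}
\item The pairs \((g^{-1}[0,1],g^{-1}(1))\) form a \(\mu\)-equivariantly locally
trivial family over the space of nondegenerate forms. (Along a path of forms,
integrate the homogeneous vector field \(-\dot g\,\overline{\nabla g}/|\nabla g|^2\).)
\item The action of \(\mu\) on \(L(g)\) commutes with the monodromy. It is itself
generated by the monodromy of the loop \(e^{i\vartheta}g\).
\item The Seifert form on \(L(g)\) is unimodular and invariant under monodromy.
\item For forms in separate variables, the join of cycles gives an isomorphism
\(L(g)\otimes L(p)\cong L(g+p)\), compatible with \(\mu\) and with deformations of
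\(g\) and \(p\).
\end{itemize}

Let \(S\) be the space of forms of degree \(d\) in \(x,y,z,u,v\), and let
\(S^\circ\subset S\) be the nondegenerate locus. Consider the degenerate form
\[
g_*=x^{d-2}yz+p,\qquad p=u^d+v^d .
\]
It is invariant under the \(\Gm\)-action
\(\lambda\cdot(x,y,z,u,v)=(x,\lambda y,\lambda^{-1}z,u,v)\).

We now construct a cycle swept out by this action. Let \(t\) be a generator of
\(\mu\) and let \(\mathfrak a\subset\Z[\mu]\) be the augmentation ideal. Then
\(L(p)=\mathfrak a\otimes\mathfrak a\), with the diagonal action of \(\mu\).
Represent the class
\[
c\coloneqq t(t-1)\otimes(1-t)\in L(p)
\]
by a loop \(c\colon S^1\to p^{-1}(1)\). Define
\(\psi\colon S^3=S^1*S^1\to g_*^{-1}(1)\) by
\[
\psi(a,a',\rho)=\bigl(\rho^{1/d}(a,a^{2-d},1),\,(1-\rho)^{1/d}c(a')\bigr),
\qquad 0\leq\rho\leq1 .
\]
For \(g\in S\) close to \(g_*\), set
\[
\phi_g\colon S^1\times S^3\to g^{-1}(1),\qquad
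\phi_g(\lambda,\xi)=g(\lambda\cdot\psi(\xi))^{-1/d}\,(\lambda\cdot\psi(\xi)),
\]
using the root close to \(1\). Extend \(\psi\) and \(\phi_g\) radially to the ball
\(D^4\). Then
\begin{equation}\label{eq:phi}
g(\phi_g(\lambda,\xi))=|\xi|^d,\qquad \phi_{g_*}(\lambda,\xi)=\lambda\cdot\psi(\xi).
\end{equation}
The classes \(\gamma\coloneqq(\phi_g)_*[S^1\times S^3]\) form a flat section of the
lattices \(L(g)\) for \(g\in S^\circ\) close to \(g_*\).

As base point of \(S^\circ\) we take \(g'+p\), where
\(g'=x^{d-2}yz-\eta(x^d+y^d+z^d)\) and \(\eta>0\) is small. Let
\(L=L(g')\otimes L(p)\) be its lattice, and let \(\Gamma\) be the image of
\(\pi_1(S^\circ)\) in \(\operatorname{Aut}(L)\). The aim of this section is the
following.

\begin{proposition}\label{prop:generate}
The \(\Gamma\)-orbit of \(\gamma\) generates \(L\).
\end{proposition}

\begin{lemma}\label{lem:coinv}
The coinvariants \(L_\Gamma\) are zero, and \((L/\ell L)^\Gamma=0\) for every
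prime \(\ell\).
\end{lemma}
\begin{proof}
The Wang sequence of \(p\colon\CC^2\setminus p^{-1}(0)\to\CC^*\) identifies
\(\HH^1(p^{-1}(1),\FF_\ell)^\mu\) with \(\FF_\ell^d/\FF_\ell(1,\dots,1)\). The
coordinates correspond to the \(d\) lines of \(p^{-1}(0)\), and the monodromy of
binary forms permutes them through the full symmetric group. If a transposition
changes a vector by a multiple of \((1,\dots,1)\), this multiple is zero, since
\(d\geq3\). So the quotient has no nonzero invariant vector.

As \(\mu\) acts through the monodromy, there is no nonzero invariant homomorphism
\(L(p)\to\FF_\ell\), for any \(\ell\). Hence the coinvariants of \(L(p)\) vanish,
and so do those of \(L=L(g')\otimes L(p)\). Finally, the Seifert form identifies
\((L/\ell L)^\Gamma\) with \(\operatorname{Hom}(L_\Gamma,\FF_\ell)\).
\end{proof}

\begin{lemma}\label{lem:free}
There is a \(\Z[\mu]\)-linear map \(\theta\colon L\to\Z[\mu]\) with
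\(\theta(\gamma)=1\).
\end{lemma}
\begin{proof}
Consider the torus \(\{|x|=|y|=|z|=1,\ x^{d-2}yz=1\}\). Rescale it by
\(g'^{-1/d}\) so that it lies in \(g'^{-1}(1)\), and let \(\tau\in L(g')\) be its
class. The collapsing map \(S^1\times(S^1*S^1)\to(S^1\times S^1)*S^1\) has degree
\(\pm1\), so \(\gamma=\pm\tau\otimes c\). The group \(\mu\) acts on the torus by
translations, hence fixes \(\tau\).

The oriented surface \(g'^{-1}(1)\cap\mathbb R_{>0}^3\) is closed in
\(g'^{-1}(1)\), because \(g'\leq0\) on the boundary of the orthant. It meets the
rescaled torus transversally in one point, a multiple of \((1,1,1)\). So there is
a homomorphism \(\theta'\colon L(g')\to\Z\) with \(\theta'(\tau)=1\).

The elements \(a_k=t^k(t-1)\), \(0\leq k\leq d-2\), are a \(\Z\)-basis of
\(\mathfrak a\). Hence the \(a_k\otimes1\) are a \(\Z[\mu]\)-basis of
\(\mathfrak a\otimes\Z[\mu]\) for the diagonal action. In this basis
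\(c=a_1\otimes1-t(a_0\otimes1)\), so the coefficient of \(a_1\otimes 1\) in \(c\)
is \(1\). Taking the constant term of this coefficient gives a homomorphism
\(\theta''\colon L(p)\to\Z\) with \(\theta''(c)=1\) and \(\theta''(\zeta c)=0\) for
\(1\neq\zeta\in\mu\). Put
\(\theta(\omega)=\pm\sum_{\zeta\in\mu}(\theta'\otimes\theta'')(\zeta^{-1}\omega)\,\zeta\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:generate}]
The discriminant \(S\setminus S^\circ\) is an irreducible hypersurface. So
\(\Gamma\) is generated by the conjugates of the monodromy \(\sigma\) around a form
defining a threefold with one node.

The Milnor fibre of \(g\) is a \(\mu\)-cover of \(\PP^4\setminus\{g=0\}\), and the
geometric monodromy is the identity outside the preimage of a small ball around
the node. The complement of the smoothed hypersurface in this ball is homotopy
equivalent to \(S^1\vee S^4\). Its \(\mu\)-cover is connected, so the cover has
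\(\HH_4\cong\Z[\mu]\). The map \(\sigma-1\) factors through this group. Therefore
\[
\sigma(\omega)=\omega+\chi(\omega)\,\delta
\]
for some \(\delta\in L\) and some \(\Z[\mu]\)-linear map \(\chi\colon L\to\Z[\mu]\).

Let \(L'\) be the span of \(\Gamma\gamma\). It is a \(\Z[\mu]\)-submodule. If
\(L'\neq L\), there is a maximal ideal \(\mathfrak m\subset\Z[\mu]\) with
\(L'+\mathfrak mL\neq L\).

Suppose that \(\chi(L')\not\subset\mathfrak m\). Then \(\delta\in L'+\mathfrak mL\).
So \(\sigma\) and its conjugates act trivially on \(L/(L'+\mathfrak mL)\), which
contradicts \(L_\Gamma=0\).

Hence \(\chi(L')\subset\mathfrak m\). Then \(\sigma\) and its conjugates fix the
image of \(L'\) in \(L/\mathfrak mL\) pointwise. The image of \(\gamma\) is nonzero
by Lemma~\ref{lem:free}, and it is fixed by \(t\). Thus \(\mathfrak m=(\ell,t-1)\)
for a prime \(\ell\). Multiplication by \(\nu=\sum_{\zeta\in\mu}\zeta\in\Z[\mu]\)
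is then a \(\Gamma\)-equivariant map \(L/\mathfrak mL\to L/\ell L\). So
\(\nu\gamma\) is invariant modulo \(\ell\). It is nonzero modulo \(\ell\) because
\(\theta(\nu\gamma)=\nu\). This contradicts Lemma~\ref{lem:coinv}.
\end{proof}

\begin{corollary}\label{cor:curve}
There are a smooth connected projective curve \(B\), a dense open subset
\(B'\subset B\) and a morphism \(B'\to S\), \(\beta\mapsto g_\beta\), with the
following properties.
\begin{enumerate}
\item The preimage \(B^\circ\) of \(S^\circ\) is nonempty, and the local system
\(L(g_\beta)\otimes\Lambda\) on \(B^\circ\) is the constant system
\(L\otimes\Lambda\).
\item Let \(\Sigma\subset B'\) be the preimage of \(g_*\). For
\(\alpha\in\Sigma\), let \(\gamma_\alpha\in L\otimes\Lambda\) be the value of the
section \(\gamma\) near \(\alpha\). Then the \(\gamma_\alpha\) generate
\(L\otimes\Lambda\).
\end{enumerate}
\end{corollary}
\begin{proof}
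Let \(\widetilde S\) be the normalization of \(S\) in a connected finite Galois
cover of \(S^\circ\) which trivializes \(L\otimes\Lambda\). Since \(\widetilde S\)
is normal, \(\gamma\) has a single value near each point above \(g_*\). These
values form a full monodromy orbit, so they generate by
Proposition~\ref{prop:generate}. Choose an irreducible curve in \(\widetilde S\)
through all these points and through a point above \(S^\circ\). Let \(B'\) be its
normalization and \(B\) the smooth completion of \(B'\).
\end{proof}

\section{Vanishing of equivariant cycle classes}\label{sec:vanishing}

Fix integers \(b\geq 1\) and \(s\geq0\), and put \(N=5b+s\). On
\((B')^b\times\Aff^N\) consider the functions
\[
f_i=g_{\beta_i}(\mathbf x_i)\quad(1\leq i\leq b),\qquad
f=f_1+\dots+f_b+w_1^d+\dots+w_s^d .
\]
The group \(\mu\) acts on \(\Aff^N\) by scaling, and trivially on all parameter
spaces. For a \(\mu\)-variety \(Y\) we write
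\(Y_\mu=(Y\times(\Aff^M\setminus0))/\mu\), where \(M\) is fixed and large. For a
topological \(\mu\)-space we use the unit sphere in place of
\(\Aff^M\setminus 0\). These spaces compute equivariant cohomology \(\HH^*_\mu\) in
the degrees we need.

Let \(U\) be an irreducible quasi-projective variety with an \'etale morphism to
\((B^\circ)^b\). Let \(D\subset U\times\CC^N\) be the set where all \(b+s\) summands
of \(f\) lie in \([0,1]\). Let \(\partial D\subset D\) be the set where at least one
summand equals \(1\). Note that \(f\neq0\) on \(\partial D\).

Put \(V=\operatorname{Hom}(L,\Lambda)\) and
\(V_0=\operatorname{Hom}(\mathfrak a,\Lambda)^{\otimes s}\). The pair
\((D,\partial D)\) is locally trivial over \(U\). By the K\"unneth formula the
cohomology of its fibres is concentrated in degree \(N\), where it is the constant
system \(\VV\coloneqq V^{\otimes b}\otimes V_0\). Hence
\[
\HH_\mu^{N+j}(D,\partial D)=\HH^j_\mu(U,\VV).
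\]

\begin{proposition}\label{prop:vanishing}
Let \(\mathcal Z\) be a \(\mu\)-invariant cycle of codimension \(m\) on
\(U\times\Aff^N\), supported in \(\{f=0\}\). Write \(2m=N+j\), and assume
\(0\leq7j<b\). Let \(\kappa\in\HH^j_\mu(U,\VV)\) be the restriction to
\((D,\partial D)\) of the cycle class
\[
[\mathcal Z]\in\HH^{2m}_\mu(U\times\Aff^N,\{f\neq0\}).
\]
Then \(\kappa\) vanishes on a dense Zariski open subset of \(U\).
\end{proposition}

We first set up some notation. A \emph{cube} \(K\) in an additive category
consists of objects \(K_I\), for \(I\subset\{1,\dots,b\}\), and commuting maps
\(K_I\to K_{I\setminus\{i\}}\). We always write \(J\) for the complement of \(I\).

Let \(C(K)\) be the chain complex which has one copy of \(K_I\), in degree
\(|I\setminus A|\), for each pair \(A\subset I\). Its differential is the signed
sum, over \(i\in I\setminus A\), of the identity to the term \((A\cup\{i\},I)\) and
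the given map to the term \((A,I\setminus\{i\})\). This is a cellular chain complex
of \([0,1]^b\): the pair \((A,I)\) is the face on which the coordinates in \(A\)
are \(0\) and those in \(J\) are \(1\). It is an iterated mapping cylinder, so the
augmentation \(C(K)\to K_\emptyset\) is a homotopy equivalence. Let
\[
C'(K)\subset C(K)
\]
be the subcomplex formed by the terms with \(|A|\geq b-j\). For a cube with
reversed arrows we get in the same way cochain complexes
\(K_\emptyset\to C(K)\to C'(K)\).

For small \(\eps\geq0\), let \(\Delta^\eps\subset B'\) be the union of the closed
discs of radius \(\eps\) around the points of \(\Sigma\), so that
\(\Delta^0=\Sigma\). Let \(R\) be the \(\mu\)-module of functions
\(\mu\to\Lambda\). Let \(\mathcal I^\eps\) be the constant sheaf \(R\) on
\(\Delta^\eps\), pushed forward to \(B\). There is an equivariant map from the
constant sheaf \(V\) to \(\mathcal I^\eps\), given on the disc around \(\alpha\) by
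\begin{equation}\label{eq:functional}
\omega\mapsto\bigl(\zeta\mapsto\omega(\zeta\gamma_\alpha)\bigr).
\end{equation}
On \(B^b\) we obtain a cube with reversed arrows and a complex
\[
\mathcal G_I^\eps=V_0\otimes\bigl((\mathcal I^\eps)^{\boxtimes I}\boxtimes V^{\boxtimes J}\bigr),
\qquad \mathcal Q^\eps=C'(\mathcal G^\eps),
\]
together with a map \(\VV\to\mathcal Q^\eps\).

The first lemma says that \(\mathcal Q^0\) detects all classes of degree \(j\),
whatever the cover \(U\) is.

\begin{lemma}\label{lem:detect}
Let \(\iota\colon U\to T\) be a projective compactification such that
\(U\to B^b\) extends to \(\pi\colon T\to B^b\). Then there is a Zariski closed
subset \(G\subset T\) of dimension at most \(j\) such that the map
\[
\HH^j_\mu(U,\VV)=\HH^j_\mu(T,\VV\otimes R\iota_*\Lambda)\to
\HH^j_\mu(G,\pi^*\mathcal Q^0\otimes R\iota_*\Lambda)
\]
is injective.
\end{lemma}
\begin{proof}
Put \(\mathcal A=R(\pi\iota)_*\Lambda\). Call \(W\subset B^b\) a \emph{box} if it is
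a product of points and nonempty affine open subsets of \(B\). We claim that
\begin{equation}\label{eq:artin}
\HH^i_c(W,\mathcal A)=0\quad\text{for every box \(W\) and all } i<\dim W .
\end{equation}
To see this we may replace \(\Lambda\) by \(\FF_\ell\). Since \(\pi\iota\) is
\'etale, \(\mathcal A[b]\) lies in \({}^pD^{\geq0}\). Restriction to a principal
divisor has perverse amplitude \([-1,0]\), so \(\mathcal A|_W[\dim W]\) lies in
\({}^pD^{\geq0}\). As \(W\) is affine, \eqref{eq:artin} follows from Artin's
vanishing theorem. For both facts see~\cite[\S4.1]{BBD}.

Say that a complex on a power of \(B\) has \emph{depth} at least \(k\) if it is an
iterated extension of complexes \(\Lambda_W[-e]\) with \(W\) a box and
\(\dim W+e\geq k\). Here \(\Lambda_W\) is extended by zero. Such bounds add under
exterior products. The sheaf \(\mathcal I^0\) and the constant sheaf \(\Lambda_B\)
have depth at least \(0\).

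The complex \([V\to\mathcal I^0]\), placed in degrees \(0\) and \(1\), has depth at
least \(1\). Indeed, the map \(V\to R^\Sigma\) given by~\eqref{eq:functional} is
dual to a surjection of free \(\Lambda\)-modules, by Corollary~\ref{cor:curve}. So
it is injective with free cokernel, and we have an exact sequence of complexes of
sheaves on \(B\)
\[
0\to[V\to\mathcal I^0]\to[R^\Sigma\to\mathcal I^0]\to R^\Sigma/V\to0 .
\]
The middle term is quasi-isomorphic to
\(\bigoplus_\alpha R_{B\setminus\{\alpha\}}\), which has depth at least \(1\). So
does \((R^\Sigma/V)[-1]\).

Let \(\mathcal F\) be the kernel of \(C(\mathcal G^0)\to\mathcal Q^0\). It consists
of the terms with \(|A|<b-j\). Filtering by \(|A|\), we find graded pieces which are
sums of the complexes
\[
V_0\otimes\bigl((\mathcal I^0)^{\boxtimes A}\boxtimes[V\to\mathcal I^0]^{\boxtimes A^c}\bigr),
\qquad |A^c|\geq j+1 .
\]
So \(\mathcal F\) has depth at least \(j+1\). By~\eqref{eq:artin} and the projection
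formula,
\[
\HH^i(T,\pi^*\mathcal F\otimes R\iota_*\Lambda)=\HH^i(B^b,\mathcal F\otimes\mathcal A)=0
\quad\text{for } i\leq j .
\]
The same then holds for equivariant cohomology. Since
\(C(\mathcal G^0)\simeq\VV\), the group \(\HH^j_\mu(U,\VV)\) injects into
\(\HH^j_\mu(T,\mathcal K)\), where
\(\mathcal K=\pi^*\mathcal Q^0\otimes R\iota_*\Lambda\).

The complex \(\mathcal K\) is bounded, constructible and in degrees \(\geq0\).
Choose Zariski closed subsets \(T=G_b\supset G_{b-1}\supset\dots\supset G_j\) with
\(\dim G_k\leq k\), such that each \(G_k\setminus G_{k-1}\) is smooth and affine of
pure dimension \(k\) (or empty), and the cohomology sheaves of \(\mathcal K\) are
locally constant on it. Then \(\HH_c^i(G_k\setminus G_{k-1},\mathcal K)=0\) for
\(i<k\). Take \(G=G_j\). We get \(\HH^i_c(T\setminus G,\mathcal K)=0\) for
\(i\leq j\), so \(\HH^j_\mu(T,\mathcal K)\) injects into
\(\HH^j_\mu(G,\mathcal K)\).
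\end{proof}

To use that \(\mathcal Z\) is algebraic we need motivic cohomology
\(\HH^{i,k}\), defined as the cdh hypercohomology of \(\Lambda(k)\). It makes sense
for singular varieties, for pairs, and for bounded complexes of direct summands of
pairs. We use the following properties, see~\cite{SV,MVW}.
\begin{itemize}
\item It has Mayer--Vietoris sequences for abstract blow-ups.
\item If \(Y\) is smooth and \(W\subset Y\) is closed, then
\(\HH^{i,k}(Y,Y\setminus W)=0\) for \(i>2k\). Cycles of codimension \(k\) supported
in \(W\) have classes in \(\HH^{2k,k}(Y,Y\setminus W)\).
\item \(\HH^{i,k}(\Gm\times Y)=\HH^{i,k}(Y)\oplus\HH^{i-1,k-1}(Y)\), where the
second summand is the kernel of restriction to \(\{1\}\times Y\).
\item There is a natural map \(\HH^{i,k}\to\HH^i\), compatible with cycle classes.
\end{itemize}

\begin{lemma}\label{lem:weights}
Let \(Y\to P\) be a smooth equivariant morphism of quasi-projective
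\(\mu\)-varieties, and let \(W\subset Y\) be closed and invariant. Then
\[
\HH^{i,k}(Y_\mu,(Y\setminus W)_\mu)=0\quad\text{for } i>2k+\dim P .
\]
\end{lemma}
\begin{proof}
We may assume \(P\) reduced. If \(P\) is smooth then so is \(Y_\mu\), and the claim
holds. In general, let \(P'\to P\) be an equivariant resolution. Let \(Q\subset P\)
be the singular locus and \(Q'\subset P'\) its preimage. In the Mayer--Vietoris
sequence, our group lies between the group of degree \(i-1\) over \(Q'\) and the
groups of degree \(i\) over \(P'\) and \(Q\). Since \(Q\) and \(Q'\) have dimension
less than \(\dim P\), we conclude by induction.
\end{proof}

The next lemma provides a model on which the class of \(\mathcal Z\) extends, and
on which the groups \(\Gm\) still act.

\begin{lemma}\label{lem:model}
After shrinking \(U\), there are a compactification \(T\) as in
Lemma~\ref{lem:detect} and an integral quasi-projective \(\mu\)-variety \(Y\),
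containing \(U\times\Aff^{5b}\) as an invariant open subset, with the following
properties.
\begin{enumerate}
\item The projection to \(U\) and the functions \(f_i\) extend to a proper morphism
\(Y\to T\times\Aff^b\). The fibres of \(Y\to T\) have dimension at most \(5b\).
\item There are invariant open subsets \(Y_I\subset Y\), with \(Y_\emptyset=Y\) and
\(Y_I\subset Y_{I\setminus\{i\}}\), and equivariant decompositions
\[
Y_I=(\Aff^5)^I\times P_I
\]
extending the obvious decompositions of \(U\times\Aff^{5b}\). The projection to
\(T\) and the functions \(f_i\), \(i\in J\), make \(P_I\) proper over
\(\pi^{-1}((B')^I\times B^J)\times\Aff^J\).
\item The class \([\mathcal Z]\) is induced by a class
\(\tilde\kappa\in\HH^{2m,m}\bigl((Y\times\Aff^s)_\mu,\{f\neq0\}\bigr)\).
\end{enumerate}
\end{lemma}
\begin{proof}
Let \(E\subset B\times\PP^5\times\Aff^1\) be the closure of the graph of
\((\beta,\mathbf x)\mapsto g_\beta(\mathbf x)\). It is a \(\mu\)-variety, projective
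over \(B\times\Aff^1\), and it contains \(B'\times\Aff^5\) as an open subset.
Choose a projective compactification \(T_0\) of \(U\) mapping to \(B^b\). Let
\(Y^0\) be the closure of \(U\times\Aff^{5b}\) in \(T_0\times_{B^b}E^b\). The part
of \(Y^0\) above \((B'\times\Aff^5)^I\times E^J\) is a product with
\((\Aff^5)^I\), as in (2).

Let \(Y^1\to Y^0\) be the functorial resolution~\cite[Thm.~3.36]{Kollar}. It is
projective, is an isomorphism over the smooth locus, and commutes with smooth
morphisms. So it preserves the action of \(\mu\) and these products. The closure of
\(\mathcal Z\) in the smooth variety \(Y^1\times\Aff^s\) is an invariant cycle
supported in \(\{f=0\}\). It defines a class as in (3) for \(Y^1\).

Shrink \(U\) so that \(Y^1\to T_0\) is flat over \(U\). By~\cite[Thm.~5.2.2]{RG},
there is a blow-up \(T\to T_0\) with centre outside \(U\) such that the strict
transform \(Y\) of \(Y^1\) is flat over \(T\). This gives (1). The strict transform
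preserves the products, which gives (2). Pulling back the class from \(Y^1\) gives
(3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vanishing}]
Take \(T\) and \(Y\) from Lemma~\ref{lem:model}, and \(G\) from
Lemma~\ref{lem:detect}. We show that the image of \(\kappa\) under the injection of
Lemma~\ref{lem:detect} is zero. Put
\[
T_I^\eps=\pi^{-1}\bigl((\Delta^\eps)^I\times B^J\bigr).
\]
We allow formal integral combinations of maps of pairs, and images of idempotents.
For a pair with factors \(\Gm\) or \(S^1\) indexed by \(I\), let \(e_i\) be the map
which replaces the \(i\)-th of these coordinates by \(1\). The \emph{reduced part}
of the pair is the image of the idempotent \(\prod_{i\in I}(1-e_i)\).

\smallskip
\emph{Step 1: an algebraic cube.}
Let \(P_{I,G}\) be the preimage of \(G\cap T_I^0\) in \(P_I\), with its reduced
structure. By Lemma~\ref{lem:model},
\begin{equation}\label{eq:dim}
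\dim P_{I,G}\leq j+5|J| .
\end{equation}
On \(Y_{I,G}\coloneqq(\Aff^5)^I\times P_{I,G}\times\Aff^s\) we have
\(f_i=g_*(\mathbf x_i)\) for \(i\in I\). So \(\Gm^I\) acts on \(Y_{I,G}\), preserves
\(f\) and commutes with \(\mu\). Let \(K_I\) be the reduced part of
\[
\Gm^I\times\bigl((Y_{I,G})_\mu,\{f\neq0\}\bigr).
\]
Define \(K_I\to K_{I\setminus\{i\}}\) by letting the \(i\)-th factor \(\Gm\) act, and
then including \(Y_{I,G}\) in \(Y_{I\setminus\{i\},G}\). This is a cube.

The term \((A,I)\) of \(C'(K)\) contributes to \(\HH^{2m,m}(C'(K))\) through the
group
\[
\HH^{2m-|I\setminus A|,\,m}(K_I)=\HH^{2k+|A|,\,k}\bigl((Y_{I,G})_\mu,\{f\neq0\}\bigr),
\qquad k=m-|I| .
\]
Here \(|A|\geq b-j>6j\) and \(|J|\leq j\). So \(|A|>\dim P_{I,G}\)
by~\eqref{eq:dim}, and the group is zero by Lemma~\ref{lem:weights}. Therefore
\(\HH^{2m,m}(C'(K))=0\). In particular, the pullback of \(\tilde\kappa\) to
\(C'(K)\) is zero.

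\smallskip
\emph{Step 2: a compact cube.}
Let \(O\) be a compact subset of \(T\), and let \(\eps\geq0\) be small. Let
\(D_I^\eps(O)\subset P_I\times\CC^s\) be the set of points above
\(O\cap T_I^\eps\) at which all \(f_i\) with \(i\in J\) and all \(w_k^d\) lie in
\([0,1]\). It is compact by Lemma~\ref{lem:model}(2). Consider the compact space
\[
\bigl((\mu\times S^1\times D^4)^I\times D_I^\eps(O)\bigr)_\mu ,
\]
where \(\mu\) acts on each factor \(\mu\times S^1\times D^4\) by translating the
first coordinate. Take it relative to the closed subset where a coordinate in
\(D^4\) has norm one, or some \(f_i\) with \(i\in J\) equals \(1\), or some
\(w_k^d\) equals \(1\). Let \(K_I^\eps(O)\) be the reduced part of this pair.

Define \(K_I^\eps(O)\to K_{I\setminus\{i\}}^\eps(O)\) by sending the \(i\)-th
coordinate \((\zeta,\lambda,\xi)\) to
\[
\mathbf x_i=\zeta\,\phi_{g_{\beta_i}}(\lambda,\xi),
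\]
and using the inclusion \(\Aff^5\times P_I\subset P_{I\setminus\{i\}}\). By the first
formula in~\eqref{eq:phi} these are maps of pairs, and they form a cube. The pair
\(K_\emptyset^\eps(O)\) is contained in \(((Y\times\Aff^s)_\mu,\{f\neq0\})\). So
\(\tilde\kappa\) induces classes
\[
\kappa^\eps(O)\in\HH^{2m}\bigl(C'(K^\eps(O))\bigr).
\]

For \(\eps=0\) and \(O=G\), the assignments
\((\zeta,\lambda,\xi)\mapsto(\lambda,\zeta\psi(\xi))\in\Gm\times\Aff^5\) define a
map of cubes \(K^0(G)\to K\), by the second formula in~\eqref{eq:phi}. Hence
\(\kappa^0(G)=0\) by Step~1.

Now let \(\eps>0\) tend to zero, and let \(O\) run through the compact
neighbourhoods of \(G\). The compact pairs defining \(K^\eps(O)\) decrease to those
defining \(K^0(G)\). By continuity of sheaf cohomology on compact spaces,
\begin{equation}\label{eq:tube}
\kappa^\eps(O)=0\quad\text{for all sufficiently small \(\eps>0\) and \(O\).}
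\end{equation}

\smallskip
\emph{Step 3: restriction to \(U\).}
In the definition of \(K_I^\eps(O)\), replace \(P_I\) by its open subset
\(U\times(\Aff^5)^J\). This gives a cube of pairs which are locally trivial over
the sets \(U\cap O\cap T_I^\eps\).

The reduced part of \(\mu\times S^1\times(D^4,S^3)\) has cohomology \(R\),
concentrated in degree \(5\). So, before taking the Borel construction, the derived
direct image of the \(I\)-th term on \(U\cap O\) is concentrated in degree \(N\),
where it is \(\pi^*\mathcal G_I^\eps\). By the definition of \(\gamma_\alpha\), the
maps of the cube induce~\eqref{eq:functional}. A cube of complexes concentrated in
one degree is quasi-isomorphic, by truncation, to its cube of cohomology sheaves.
Thus the restriction of \(\kappa^\eps(O)\) is the image of \(\kappa\) in
\[
\HH^j_\mu(U\cap O,\pi^*\mathcal Q^\eps).
\]
By~\eqref{eq:tube}, this image is zero for small \(\eps>0\) and \(O\).

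For each \(I\), the sets \(O\cap T_I^\eps\) form a fundamental system of
neighbourhoods of the compact set \(G\cap T_I^0\). So both maps
\[
R\Gamma(U\cap O\cap T_I^\eps,\Lambda)\leftarrow R\Gamma(O\cap T_I^\eps,R\iota_*\Lambda)
\to R\Gamma(G\cap T_I^0,R\iota_*\Lambda)
\]
become quasi-isomorphisms in the direct limit. Applying this to each term of
\(\mathcal Q^\eps\), we get
\[
\varinjlim_{\eps,O}\HH^j_\mu(U\cap O,\pi^*\mathcal Q^\eps)
\cong\HH^j_\mu(G,\pi^*\mathcal Q^0\otimes R\iota_*\Lambda),
\]
compatibly with the maps from \(\HH^j_\mu(U,\VV)\). So \(\kappa\) maps to zero in
the group on the right, and \(\kappa=0\) by Lemma~\ref{lem:detect}.
\end{proof}

\section{Proof of divisibility of the degrees}

\begin{theorem}\label{thm:sums}
Let \(n+2=5b+s\) with \(s\geq 0\), and let \((g_1,\dots,g_b)\in S^b\) be very
general. Let \(X\subset\PP^{n+1}\) be defined by
\[
g_1(\mathbf{x}_1)+\dots+g_b(\mathbf{x}_b)+w_1^d+\dots+w_s^d=0 .
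\]
If \(0\leq 7(n-2r)<b\), then \(d\) divides the degree of every \(r\)-dimensional
subvariety of \(X\).
\end{theorem}
\begin{proof}
Fix the Hilbert polynomial of a subscheme of \(\PP^{n+1}\) of dimension \(r\) and
degree \(e\). The tuples for which \(X\) contains a subscheme with this polynomial
form a closed subset of \(S^b\), because the relative Hilbert scheme is proper.
There are countably many polynomials. So it suffices to show that \(d\mid e\) when
this subset is all of \(S^b\).

In that case the relative Hilbert scheme over \((B^\circ)^b\) is surjective. A
multisection gives an irreducible \(U\), \'etale over \((B^\circ)^b\), and a flat
family of such subschemes over \(U\). After shrinking \(U\), the cones over their
\(r\)-cycles form a \(\mu\)-invariant cycle \(\mathcal Z\) on \(U\times\Aff^N\),
where \(N=n+2\). It is supported in \(\{f=0\}\) and has codimension \(m=n+1-r\).
Thus \(2m=N+j\) with \(j=n-2r\).

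By Proposition~\ref{prop:vanishing}, we may assume that \([\mathcal Z]\) restricts
to zero on \((D,\partial D)\). Let \(o\in U\) be a general point. Since \(D\)
contains the fixed point \((o,0)\), the equivariant class of \(\mathcal Z\)
restricts to zero in
\[
\HH^{2m}_\mu(\{(o,0)\})=\HH^{2m}(\mu,\Lambda)=(\Z/d)\cdot h^m ,
\]
where \(h\) is the first Chern class of the standard character.

On the other hand, for the scaling action of \(\Gm\), the cone over a cycle of
codimension \(m\) and degree \(e\) in \(\PP^{N-1}\) has equivariant class
\(e\,h^m\). This is seen by restricting to \(\Aff^N\setminus0\), as \(m<N\).
Restricting from \(\Gm\) to \(\mu\), we find that the class above is \(e\,h^m\).
Hence \(d\mid e\).
\end{proof}

\begin{theorem}\label{thm:general}
Let \(X\subset\PP^{n+1}\) be a very general hypersurface of degree \(d\geq3\). Then
\(d\) divides the degree of every subvariety of \(X\) of dimension
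\(r\geq(17n+2)/35\).
\end{theorem}
\begin{proof}
For \(2r>n\) this is the Lefschetz hyperplane theorem. Otherwise put \(j=n-2r\) and
\(b=7j+1\). The assumption on \(r\) gives \(35j\leq n-4\), so \(5b\leq n+2\). By
Theorem~\ref{thm:sums}, there is a hypersurface of degree \(d\) in \(\PP^{n+1}\) on
which all \(r\)-dimensional subschemes have degree divisible by \(d\).

Consider a Hilbert polynomial of subschemes of dimension \(r\) whose degree is not
divisible by \(d\). The hypersurfaces containing such a subscheme form a closed
subset, which is proper by what we have just seen. A very general \(X\) lies outside
these countably many subsets.
\end{proof}

\section{Failure of the integral Hodge and Tate conjectures}\label{sec:applications}

In this section \(X\subset\PP^{n+1}\) is very general of degree \(d\geq3\), and
\(r\) is an integer with
\[
\frac{17n+2}{35}\leq r<\frac n2 .
\]
There are \(n/70+O(1)\) such integers. At least one exists for every odd
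\(n\geq39\) and every even \(n\geq74\).

\begin{corollary}\label{cor:hodge}
The defect of the integral Hodge conjecture for \(r\)-cycles on \(X\) is
\(\mathrm{Z}_{2r}(X)=\Z/d\).
\end{corollary}
\begin{proof}
The degree identifies \(\HH_{2r}(X,\Z)\) with \(\Z\). The algebraic classes lie in
\(d\Z\) by Theorem~\ref{thm:general}, and a linear section has degree \(d\).
\end{proof}

\begin{corollary}\label{cor:lines}
If \(d=3\), there is a Hodge class in \(\HH_{2r-2}(F(X),\Z)\) no multiple of which
by an integer prime to \(3\) is algebraic.
\end{corollary}
\begin{proof}
The Fermat cubic of dimension \(n\) contains a linear space \(\PP^r\). The lines in
this space through a fixed point form an \((r-1)\)-cycle on its variety of lines,
whose image under the cylinder map has degree one. The varieties of lines form a
smooth projective family over the connected space of smooth cubics. So parallel
transport gives a class \(\omega\in\HH_{2r-2}(F(X),\Z)\) whose image in
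\(\HH_{2r}(X,\Z)\) has degree one.

The cohomology of \(F(X)\) is of Tate type in degrees below \(n-2\),
see~\cite{DM} or~\cite{GS}. Since \(2r-2<n-2\), the class \(\omega\) is a Hodge
class. If \(e\omega\) is algebraic, the cylinder map gives an \(r\)-cycle of degree
\(e\) on \(X\). Hence \(3\mid e\).
\end{proof}

The integral Tate conjecture fails as well, even in the weak form which allows
cycles over the algebraic closure.

\begin{corollary}
Let \(k\subset\CC\) be a finitely generated field over which \(X\) is defined, and
let \(\ell\) be a prime dividing \(d\). Then \(\mathrm{Gal}(\bar k/k)\) acts
trivially on the target of the cycle class map
\[
\CH_r(X_{\bar k})\otimes\Z_\ell\to\HH^{2n-2r}_{\mathrm{et}}(X_{\bar k},\Z_\ell(n-r)),
\]
and the cokernel of this map is \(\Z_\ell/d\neq0\).
\end{corollary}
\begin{proof}
By the Lefschetz theorem and Poincar\'e duality, the degree is a Galois equivariant
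isomorphism from the target to \(\Z_\ell\). Cycles on \(X_{\bar k}\) give cycles of
the same degree over \(\CC\). So the image is \(d\Z_\ell\) by
Theorem~\ref{thm:general}.
\end{proof}

\end{document}
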